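\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\env}{\mathsf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The optimal upper bound on the blow-up rate]{The optimal upper bound on the blow-up rate for the intercritical NLS without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
We study how fast an $H^1(\R^N)$ solution of the focusing nonlinear Schr\"odinger equation can blow up when the critical index satisfies $0<s_c<1$. We first prove, with no symmetry or decay assumption, that $\|\nabla u(t)\|_{L^2}\lesssim (T^*-t)^{-\gamma}$ in a time-averaged sense, where $\gamma=1/(2-2s_c)$ if $s_c\le 1/2$ and $\gamma=1/(2-s_c)$ if $s_c>1/2$. We then construct solutions, collapsing along circles and two-dimensional spheres, which attain this rate whenever $N\geq3$ and $s_c\ne1/2$.
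\end{abstract}

\maketitle

\section{Introduction}
This work concerns the initial value problem for the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u+|u|^{2\sigma}u=0,\quad x\in\R^N,\ t>0,\\
u(0)=u_0\in H^1(\R^N).
\end{cases}
\end{equation}
The scaling $u_\lambda(x,t)=\lambda^{1/\sigma}u(\lambda x,\lambda^2t)$ preserves the equation and the norms of $\dot H^{s_c}$ and $L^{\sigma_c}$, where $s_c=\frac N2-\frac1\sigma$ and $\sigma_c=N\sigma$. We always assume that $\sigma>0$ and that the problem is intercritical, that is, $0<s_c<1$. Then \eqref{NLS} is locally well-posed, and the maximal solution $u\in C([0,T^*);H^1)$ conserves the mass and the energy
\[
M[u]=\int|u|^2\,dx,\qquad E[u]=\frac12\int|\nabla u|^2\,dx-\frac1{2\sigma+2}\int|u|^{2\sigma+2}\,dx
\]
(see Cazenave \cite{Caz}). Solutions with $T^*<\infty$ exist by the virial argument of Glassey \cite{Gl}.

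The slowest possible blow-up rate is known. Cazenave and Weissler \cite{CW} proved that
\[
\|\nabla u(t)\|_{L^2}\gtrsim (T^*-t)^{-\frac{1-s_c}2},
\]
and the self-similar solutions constructed for small $s_c$ by Merle, Rapha\"el and Szeftel \cite{MRS10} have this rate. We are interested in the fastest one. If $|x|u_0\in L^2$, two integrations of the virial identity give
\begin{equation}\label{finvar}
\int_0^{T^*}(T^*-t)\|\nabla u(t)\|_{L^2}^2\,dt<\infty,
\end{equation}
an averaged form of $\|\nabla u(t)\|_{L^2}\lesssim(T^*-t)^{-1}$. To describe the radial theory, set
\[
\gamma_d=\frac{d}{2(d-s_c)},\qquad d=1,2,\dots,
\]
which is decreasing in $d$. For $N\ge2$, $\sigma<2$ and \emph{radial} data, Merle, Rapha\"el and Szeftel \cite{MRS14} proved that
\begin{equation}\label{radial}
\int_t^{T^*}(T^*-\tau)\|\nabla u(\tau)\|_{L^2}^2\,d\tau\le C(u_0)(T^*-t)^{2-2\gamma_{N-1}}.
\end{equation}
They also constructed collapsing ring solutions with $\|\nabla u(t)\|_{L^2}\sim(T^*-t)^{-\gamma_{N-1}}$, so that \eqref{radial} is optimal in the radial class. For the 3D cubic equation such solutions were also obtained by Holmer, Perelman and Roudenko \cite{HPR}.

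The proof of \eqref{radial}, like that of the blow-up of the critical norm by Merle and Rapha\"el \cite{MR}, uses a virial weight centered at the origin, and radial symmetry controls the nonlinear term far from the origin. When the nonlinearity is $|x|^{-b}|u|^{2\sigma}u$ with $b>0$, the decay of the coefficient can replace the symmetry. This is how Cardoso and Farah \cite{CF} and, in the presence of an inverse-square potential, Campos, Cardoso and Farah \cite{CCF} obtained blow-up rates for non-radial solutions. The translation invariant equation \eqref{NLS} has no preferred center, and its solutions can blow up along a curve \cite{HR,Zw}. Recently, Yang \cite{Ya} and Liu and Yang \cite{LY} used virial multipliers built from the one-dimensional marginals of $|u|^2$ to prove finite time blow-up below the ground state without symmetry, in the range $s_c\le1/2$. They explain in \cite[Remark 3.3]{LY} why their method stops at $s_c=1/2$. As far as we know, no upper bound on the rate was available for general $H^1$ solutions, and no bound better than \eqref{finvar} for general Schwartz data.

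Our first result gives such a bound in the whole intercritical range. Let $d_*$ be the smallest integer with $d_*\ge2s_c$, and put
\[
\gamma_*=\gamma_{d_*}=\begin{cases}\dfrac1{2-2s_c},&0<s_c\le\frac12\quad(d_*=1),\\[3mm]
\dfrac1{2-s_c},&\frac12<s_c<1\quad(d_*=2).\end{cases}
\]

\begin{thm}\label{thm1}
Let $N\ge1$ and $0<s_c<1$. There is $C=C(N,\sigma)$ with the following property. If $u_0\in H^1(\R^N)$ and the solution of \eqref{NLS} has $T^*<\infty$, then for all $t$ close enough to $T^*$
\begin{equation}\label{main}
\int_t^{T^*}(T^*-\tau)\|\nabla u(\tau)\|_{L^2}^2\,d\tau\le C\,M[u_0]^{1+\frac{2\gamma_*}{d_*}}\,(T^*-t)^{2-2\gamma_*}.
\end{equation}
In particular, $\liminf_{t\to T^*}(T^*-t)^{\gamma_*}\|\nabla u(t)\|_{L^2}<\infty$.
\end{thm}

For $s_c\ne1/2$ this improves \eqref{finvar} by a power of $T^*-t$. When $N=2$ and $s_c<1/2$, or $N=3$ and $s_c>1/2$, it is exactly \eqref{radial} with the symmetry assumption removed. In higher dimensions $\gamma_*$ is larger than $\gamma_{N-1}$, and the next theorem shows that this loss is real.

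\begin{thm}\label{thm2}
Let $0<s_c<1$ and let $d$ be an integer with $2s_c<d<N$. There are $c_0>0$ and a solution of \eqref{NLS} with $T^*<\infty$ such that
\[
\|\nabla u(t)\|_{L^2}=\frac{c_0+o(1)}{(T^*-t)^{\gamma_d}}\quad\text{as }t\to T^*.
\]
It concentrates, at a scale comparable to $(T^*-t)^{\gamma_d}$, along a $d$-dimensional sphere of radius comparable to $(T^*-t)^{1-\gamma_d}$.
\end{thm}

The case $d=N-1$ is the result of \cite{MRS14}, and our construction follows the scheme of that paper. Taking $d=d_*$, we obtain the following.

\begin{cor}\label{cor}
Let $N\ge3$ and $s_c\in(0,1)\setminus\{\frac12\}$, or $N=2$ and $s_c\in(0,\frac12)$. Then $\gamma_*$ is the largest $\gamma$ for which \eqref{NLS} has a finite time blow-up solution with $\|\nabla u(t)\|_{L^2}\gtrsim(T^*-t)^{-\gamma}$ near $T^*$.
\end{cor}

Thus the fastest rate depends on $s_c$ only. By Theorem \ref{thm2}, the radial bound \eqref{radial} fails for non-radial solutions when $N\ge4$, and when $N=3$ and $s_c<1/2$. The optimal exponent also has a jump. In $\R^3$ it tends to $1$ as the nonlinearity approaches the cubic one from below, and to $2/3$ as it approaches from above.

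Some questions remain open. We do not know whether Theorem \ref{thm1} is optimal when $s_c=1/2$ or when $N=d_*$. For the 3D cubic equation it extends \eqref{finvar} to all $H^1$ data, while the solutions of \cite{MRS14,HPR} have exponent $2/3$. Also, as in the radial case, our upper bound is an average in time and not a pointwise estimate.

Let us explain the exponents. Suppose that the mass lies in a layer of thickness $\lambda$ and amplitude $\lambda^{-1/\sigma}$ around a $d$-dimensional surface of diameter $r$, which moves at speed $1/\lambda$. Then $r^d\lambda^{2s_c-d}\sim1$ and $T^*-t\sim r\lambda$, so $\lambda\sim(T^*-t)^{\gamma_d}$. The kinetic energy of the motion has to be balanced by a soliton of negative energy in the normal variables, and this requires $d>2s_c$. Theorem \ref{thm1} says that no other geometry does better.

To prove it, we choose at each time the weight $\phi$ that minimizes $\int\phi|u(t)|^2$ in a suitable class. The minimum is a concave functional of $|u|^2$, so the motion of the weight produces no error in the virial identity. We need $D^2\phi\le I$ everywhere, and $N-d_*+1$ eigenvalues of $D^2\phi$ close to $1$ wherever $u$ concentrates. For $s_c\le1/2$ we get this from a variant of the construction in \cite{Ya,LY}, to which the triangular maximal function and the logarithmic averaging of Lemma \ref{oneD} are due. The main novelty is the case $s_c>1/2$. There the weight is the Moreau envelope of a sum, over many scales, of optimal transport potentials of two-dimensional marginals of the mass. Transport maps were used as multipliers for divergence-free tensors by Serre \cite{Se}, and the count of eigenvalues was suggested by the dimension estimates for constrained measures in \cite{ADHR}.

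Section \ref{Prel} contains notation and some standard tools. Theorem \ref{thm1} is proved in Section \ref{Upper} and Theorem \ref{thm2} in Section \ref{Spheres}. These two sections are independent.

\section{Preliminaries}\label{Prel}

The constants $c,C>0$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $N$ and $\sigma$ unless a subscript indicates otherwise. Balls $B(x,r)$ are open and $B_r=B(0,r)$. We write $\mathcal M$ for the uncentered maximal operator, $Y_\#\mu$ for the image of a measure $\mu$ under a map $Y$, $F^*$ for the Legendre transform of $F$, and
\[
K[f]=\int|\nabla f|^2\,dx,\qquad W[f]=\int|f|^{2\sigma+2}\,dx,\qquad E_+=\max\{E,0\}.
\]
The marginals of $f\in H^1(\R^N)$ are $g_i(s)=\int_{\{x_i=s\}}|f|^2$. They satisfy $\sqrt{g_i}\in H^1(\R)$ and $\|(\sqrt{g_i})'\|_{L^2}\le\|\partial_if\|_{L^2}$. For a real weight $\phi$ we set
\[
\mathcal V_\phi[f]=4\re\sum_{j,k}\int\partial^2_{jk}\phi\,\partial_jf\,\partial_k\bar f\,dx+\int\nabla\Delta\phi\cdot\nabla|f|^2\,dx-\frac{2\sigma}{\sigma+1}\int\Delta\phi\,|f|^{2\sigma+2}\,dx.
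\]

\begin{lemma}[Virial identity]\label{virial}
Let $u\in C(I;H^1)$ solve the equation in \eqref{NLS}. Assume either that $|x|u\in C(I;L^2)$ and $\phi$ is smooth with bounded derivatives of orders one to four, or that $\phi(x)=\sum_i\varphi_i(x_i)$ with $\varphi_i\in H^3(\R)$. Then $z_\phi(t)=\int\phi|u(t)|^2dx$ is of class $C^2$, and
\[
z_\phi'(t)=2\im\int\bar u\,\nabla\phi\cdot\nabla u\,dx,\qquad z_\phi''(t)=\mathcal V_\phi[u(t)].
\]
\end{lemma}
\begin{proof}
For smooth weights this is classical (see \cite[Section 6.5]{Caz}). The second case follows by density, since $H^3(\R)\subset W^{2,\infty}(\R)$ and $\|\varphi'''(x_i)f\|_{L^2}^2\le\|\varphi'''\|_{L^2}^2\|g_i\|_{L^\infty}\lesssim\|\varphi'''\|_{L^2}^2\|f\|_{H^1}^2$.
\end{proof}

The next lemma allows us to change the weight from one time to another.

\begin{lemma}\label{barrier}
Let $z,H\in C([a,b])$. Suppose that for each $t_0\in(a,b)$ there is a $C^2$ function $\tilde z\ge z$ with $\tilde z(t_0)=z(t_0)$ and $\tilde z''(t_0)\le H(t_0)$. Then $z''\le H$ in the sense of distributions.
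\end{lemma}
\begin{proof}
Let $H_2''=H$ and $\eps>0$. For any affine function $l$, the function $z-H_2-\eps t^2-l$ has no interior local minimum, since $\tilde z-H_2-\eps t^2-l$ would have one at the same point. Hence $z-H_2-\eps t^2$ is concave, and we let $\eps\to0$.
\end{proof}

Given $\delta,r_*>0$, we define the concentration set of $f$ by
\begin{equation}\label{Omega}
\Omega[f]=\Big\{x\in\R^N:\ \int_{B(x,r)}|f|^2>\delta^{1/\sigma}r^{2s_c}\ \text{ for some }0<r\le r_*\Big\}.
\end{equation}
Outside this set the potential energy is small, by an argument of Hedberg's type \cite{He}.

\begin{lemma}[Gagliardo-Nirenberg type inequality]\label{GN}
Let $f\in H^1(\R^N)$ and $h=|f|$. There is $G\ge0$ with $\|G\|_{L^2}\lesssim\|\nabla f\|_{L^2}$ such that, for a.e. $x$ and all $r>0$,
\begin{equation}\label{Poinc}
\int_{B(x,r)}|h-h(x)|^2\le |B_r|\,r^2G(x)^2.
\end{equation}
Moreover, $\int_{\R^N\setminus\Omega[f]}|f|^{2\sigma+2}\lesssim\delta\,(K[f]+r_*^{-2}M[f])$.
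\end{lemma}
\begin{proof}
Take $G=C(\mathcal M|\nabla h|^q)^{1/q}$ with $q=\max\{1,\frac{2N}{N+2}\}<2$. Then \eqref{Poinc} holds at Lebesgue points, by the Sobolev-Poincar\'e inequality on the balls $B(x,2^{-j}r)$. If also $x\notin\Omega[f]$, it gives $h(x)\le rG(x)+C\delta^{1/(2\sigma)}r^{-1/\sigma}$ for $r\le r_*$. When $h(x)>0$ we choose $r=\min\{r_*,h(x)/(2G(x))\}$ and find $h^{2\sigma+2}\lesssim\delta r^{-2}h^2\lesssim\delta(G^2+r_*^{-2}h^2)$ at $x$.
\end{proof}

Let $\psi$ be smooth, with bounded derivatives of every positive order and $D^2\psi\ge-\frac12I$. Its Moreau envelope \cite{Mo} is
\[
\env[\psi](x)=\min_y\Big(\tfrac12|x-y|^2+\psi(y)\Big).
\]
The minimum is attained only at $Y(x)$, where $Y=Y_\psi$ is the inverse of the diffeomorphism $y\mapsto y+\nabla\psi(y)$. The map $Y$ is $2$-Lipschitz, and $1$-Lipschitz if $\psi$ is convex. Differentiating, we find
\begin{equation}\label{Moreau}
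\begin{gathered}
\nabla\env[\psi]=x-Y=\nabla\psi(Y),\qquad D^2\env[\psi]=I-(I+D^2\psi(Y))^{-1},\\
|D^3\env[\psi]|\lesssim|D^3\psi(Y)|.
\end{gathered}
\end{equation}
In particular, an eigenvalue $\theta$ of $D^2\psi$ becomes the eigenvalue $\theta/(1+\theta)<1$ of $D^2\env[\psi]$.

\begin{lemma}\label{transfer}
Let $\mu$ be a finite measure with finite first moment. If $\psi$ minimizes $\int\env[\psi]\,d\mu$ in some class of such functions, then $\psi$ also minimizes $\tilde\psi\mapsto\int\tilde\psi\,d\nu$ in that class, where $\nu=(Y_\psi)_\#\mu$.
\end{lemma}
\begin{proof}
Integrate the inequality $\env[\tilde\psi]-\env[\psi]\le(\tilde\psi-\psi)\circ Y_\psi$.
\end{proof}

Finally, we recall the results on optimal transport that we need (see \cite[Theorems 2.12 and 4.8]{Vi}).

\begin{lemma}[Brenier \cite{Br}, McCann \cite{Mc}]\label{BM}
Let $g$ be a probability density on $\R^2$ with finite second moment. There is a convex function $F$ whose gradient sends $g\,dy$ to the uniform probability measure on $B_1$. Every such $F$ satisfies $\det D^2F=|B_1|\,g$ a.e. on $\{g>0\}$, where $D^2F$ is the Hessian in the sense of Alexandrov.
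\end{lemma}

\section{Upper bound for the blow-up rate}\label{Upper}

Theorem \ref{thm1} will follow by scaling from the next estimate, in which $M=M[u]$ and $E=E[u]$.

\begin{prop}\label{key}
Let $u\in C([a,b];H^1)$ solve the equation in \eqref{NLS}. Let $\tau=b-a$ and let $I$ be the middle third of $[a,b]$. Then
\begin{equation}\label{keyest}
\frac1\tau\int_IK[u(t)]\,dt\lesssim E_++M+\frac{M(1+M^{2/d_*})}{\tau^2}.
\end{equation}
If $s_c\le1/2$, we have the stronger bound
\begin{equation}\label{keyest1}
\int_a^b\min\{t-a,b-t\}\,K[u(t)]\,dt\lesssim(E_++M)\tau^2+M^3.
\end{equation}
\end{prop}

We may assume that $M>0$.

\subsection{A virial-type estimate}
We first list the properties required of the weight.

\begin{lemma}\label{adapted}
Given $C_0\geq1$, let $\delta>0$ be small enough in terms of $C_0,N,\sigma$, and let $r_*>0$. Suppose that $f\in H^1$ and $\phi$ satisfy
\begin{itemize}
\item[(A1)] $-C_0\delta I\le D^2\phi\le I$ on $\R^N$;
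\item[(A2)] $\Delta\phi\ge N-d_*+1-C_0\delta$ on $\Omega[f]$;
\item[(A3)] $\|f\nabla\Delta\phi\|_{L^2}\le C_0(\delta\|\nabla f\|_{L^2}+\delta^{-1}\|f\|_{L^2})$.
\end{itemize}
Then $\mathcal V_\phi[f]\le-cK[f]+C_{C_0,\delta,r_*}(E[f]_++M[f])$.
\end{lemma}
\begin{proof}
Put $D=N-d_*+1$. By (A3), the second term of $\mathcal V_\phi[f]$ is at most $3C_0\delta K+C_0\delta^{-3}M$. Using (A1), (A2) and Lemma \ref{GN} for the other two terms, we get
\[
\mathcal V_\phi[f]\le4K-\frac{2\sigma D}{\sigma+1}W+C_{C_0}\delta(K+W)+C_{C_0,\delta,r_*}M.
\]
Now
\[
4K-\frac{2\sigma D}{\sigma+1}W=2(\sigma D+2)E-(\sigma D-2)\Big(K+\frac W{\sigma+1}\Big),
\]
and $\sigma D-2=\sigma(2s_c-d_*+1)>0$ by the definition of $d_*$.
\end{proof}

\subsection{The case $s_c\le1/2$}
Let $\mathcal G$ be the set of functions $g=h^2$ with $0\le h\in H^1(\R)$ and $\int g=M$.

\begin{lemma}\label{oneD}
Let $\delta,\theta_1\in(0,1)$. To each $g\in\mathcal G$ one can assign a number $\mathcal B(g)$ and a function $\varphi_g\in H^3(\R)$ so that
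\begin{itemize}
\item[(i)] $0\le\mathcal B(g)\le C_{\delta,\theta_1}M^3$, $|\varphi_g|\le C_{\delta,\theta_1}M^2$, and $\mathcal B(\tilde g)\ge\mathcal B(g)-\int\varphi_g(\tilde g-g)$ for all $\tilde g\in\mathcal G$;
\item[(ii)] $-\delta\le\varphi_g''\le1$, and $\varphi_g''(s)=1$ if $\int_{s-r}^{s+r}g\ge4\theta_1r$ for some $r>0$;
\item[(iii)] $\|h\varphi_g'''\|_{L^2}\lesssim\delta\|h'\|_{L^2}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $G_{ab}(s,t)$ be the Dirichlet Green function of $-\partial^2$ on $(a,b)$, so that $\int G_{ab}(s,t)dt=\frac12(s-a)(b-s)$. For $\theta>0$ put
\[
U_\theta(s)=\sup_{a<s<b}\int_a^bG_{ab}(s,t)(g(t)-\theta)\,dt,\qquad g^\sharp(s)=\sup_{a<s<b}\frac{\int G_{ab}(s,t)g(t)\,dt}{\int G_{ab}(s,t)\,dt}.
\]
Then $U_\theta\ge0$ and $g\le g^\sharp\le2\mathcal Mg$. Since $g$ is integrable and vanishes at infinity, $O_\theta=\{U_\theta>0\}=\{g^\sharp>\theta\}$ is a bounded open set.

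If $V''=\theta-g$, then $U_\theta$ is the difference between $V$ and its convex envelope. The envelope is affine on each component of $O_\theta$, and it inherits the bound $V''\le\theta$, as one sees by translating chords. Hence $U_\theta\in C^{1,1}$ and $U_\theta''=(\theta-g)1_{O_\theta}$ a.e. At the endpoints of a component $(a,b)$ of $O_\theta$ we have $U_\theta=U_\theta'=0$, so
\begin{equation}\label{moments}
\int_a^b(g-\theta)\,dt=\int_a^b(t-a)(g-\theta)\,dt=0,\qquad b-a\le M/\theta.
\end{equation}
For $s\in(a,b)$, the supremum defining $U_\theta(s)$ is attained at this interval. Let $\varphi^\theta(s)=-\frac12(s-a)(b-s)$ on each component, and $\varphi^\theta=0$ outside $O_\theta$. Testing with the same intervals for another level $\theta'$, or for another density $\tilde g$, gives
\begin{equation}\label{subgrad}
U_{\theta'}\ge U_\theta+(\theta'-\theta)\varphi^\theta,\qquad\int\tilde U_\theta\ge-\int\varphi^\theta(\tilde g-\theta),
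\end{equation}
with equality in the second relation if $\tilde g=g$.

Choose a smooth nondecreasing function $\Gamma$, equal to $0$ near $0$ and to $1$ on $[\theta_1,\infty)$, with $\theta\Gamma'+\theta^2|\Gamma''|\le\delta$. A slowly varying function of $\log\theta$ will do. Define
\[
\mathcal B(g)=\iint\Gamma'(\theta)U_\theta(s)\,ds\,d\theta,\qquad\varphi_g=\int\Gamma'(\theta)\varphi^\theta\,d\theta.
\]
Then (i) follows from \eqref{moments} and \eqref{subgrad}. The function $\theta\mapsto U_\theta(s)$ is convex, and by \eqref{subgrad} its derivative is $\varphi^\theta(s)$ for a.e. $\theta$. So $\varphi_g=-\int\Gamma''(\theta)U_\theta\,d\theta$ has compact support, and
\begin{equation}\label{phi2}
\varphi_g''=-\int_0^{g^\sharp}\Gamma''(\theta)(\theta-g)\,d\theta=\Gamma(g^\sharp)-\Gamma'(g^\sharp)(g^\sharp-g).
\end{equation}
This gives (ii), because the interval $(s-2r,s+2r)$ shows that $g^\sharp(s)\ge\frac1{4r}\int_{s-r}^{s+r}g$.

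Next we claim that $\sqrt{g^\sharp}$ is locally absolutely continuous, with $|(\sqrt{g^\sharp})'|\le2\mathcal Mh'$. Suppose that $g^\sharp(s')<\theta<g^\sharp(s)$ and, by symmetry, that $s<s'$. Let $(a,b)$ be the component of $O_\theta$ containing $s$, so that $b\le s'$. Using intervals $(a,b')$ with $b'\downarrow s'$, and then \eqref{moments}, we get
\[
g^\sharp(s')\ge\frac2{(s'-a)^2}\int_a^{s'}(t-a)g\,dt\ge\mu\theta+(1-\mu)\min_{[b,s']}g,\qquad\mu=\frac{(b-a)^2}{(s'-a)^2}.
\]
By \eqref{moments}, $h$ takes the value $\sqrt\theta$ in $[a,b]$. The concavity of the square root now yields
\[
\sqrt\theta-\sqrt{g^\sharp(s')}\le(1-\mu)\int_a^{s'}|h'|\le\frac{2(s'-b)}{s'-a}\int_a^{s'}|h'|\le2\int_s^{s'}\mathcal Mh'.
\]
Letting $\theta\uparrow g^\sharp(s)$ proves the claim. We can therefore differentiate \eqref{phi2}, and we obtain
\[
|\varphi_g'''|=\big|\Gamma'(g^\sharp)g'-\Gamma''(g^\sharp)(g^\sharp-g)(g^\sharp)'\big|\le6\delta\,\mathcal Mh'/\sqrt{g^\sharp}.
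\]
The left-hand side vanishes where $g^\sharp$ is small, so $\varphi_g\in H^3$. Since $h\le\sqrt{g^\sharp}$, (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $s_c\le1/2$]
Take $r_*=1$ and $\theta_1=\delta^{1/\sigma}/4$. Let $g_i(t)$ be the marginals of $u(t)$ and set $z(t)=-\sum_i\mathcal B(g_i(t))$. By (i), $z$ is continuous. Given $t_0$, let $\phi(x)=\sum_i\varphi_{g_i(t_0)}(x_i)$. Then (i) also gives
\[
z(t)\le z(t_0)+z_\phi(t)-z_\phi(t_0).
\]
Since $r^{2s_c}\ge r$ for $r\le1$, (ii) shows that $\Delta\phi=N$ on $\Omega[u(t_0)]$. So (A1)--(A3) hold for $f=u(t_0)$, with $C_0$ independent of $\delta$. Fix $\delta$ small. Lemmas \ref{virial}, \ref{barrier} and \ref{adapted} give $z''\le-cK[u(t)]+C(E_++M)$. Integrating against $\min\{t-a,b-t\}$ and using $|z|\lesssim M^3$, we get \eqref{keyest1}, which implies \eqref{keyest}.
\end{proof}

\subsection{Transport potentials}
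In this subsection and the next one, $1/2<s_c<1$, and hence $N\ge2$.

Fix a smooth radial probability density $\eta$ on $\R^2$, supported in $B_3$ and positive on $\overline{B_2}$, and put $\eta_r=r^{-2}\eta(\cdot/r)$. Let $\mathcal C$ be the set of convex $1$-Lipschitz functions $F$ on $\R^2$ with $\int_{B_1}F^*\le0$. Averaging $F(y)\ge\xi\cdot y-F^*(\xi)$ over $\xi\in B_1$, we see that such functions are nonnegative. By Fatou's lemma, $\mathcal C$ is closed under locally uniform convergence.

\begin{lemma}\label{OT}
Let $\omega\neq0$ be a finite measure on $\R^2$ with finite second moment, and let $r>0$. The functional $\int F*\eta_r\,d\omega$ has a minimizer in $\mathcal C$, and every minimizer satisfies
\begin{equation}\label{OTgain}
\Delta(F*\eta_r)(y)\gtrsim\frac1r\Big(\frac{\omega(B(y,r))}{\omega(\R^2)}\Big)^{1/2}\quad\text{for all }y\in\R^2.
\end{equation}
If $\omega$ is supported in $\overline{B_3}$ and $r\le1$, every minimizer also satisfies $F(0)\le12$.
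\end{lemma}
\begin{proof}
Normalize $\omega(\R^2)=1$ and let $g=\eta_r*\omega$, so that the functional is $\int Fg$. Let $F_0$ be given by Lemma \ref{BM}. Replacing $F_0$ by the supremum of its tangent planes with slope in $\overline{B_1}$, and adding a constant, we may assume that $F_0$ is $1$-Lipschitz and $\int_{B_1}F_0^*=0$. For $F\in\mathcal C$,
\[
\int Fg\ge\int\big(F+F^*(\nabla F_0)\big)g\ge\int(y\cdot\nabla F_0)\,g=\int F_0\,g.
\]
So $F_0$ is a minimizer, and any minimizer $F$ has $\nabla F=\nabla F_0$ a.e. on $\{g>0\}$. Moreover $F(0)\le\int(F+|y|)g\le2\int|y|g$, which gives the last statement.

The distributional Laplacian of a convex function dominates the trace of its Alexandrov Hessian. By Lemma \ref{BM} and the arithmetic-geometric mean inequality, $\Delta F\ge2(|B_1|g)^{1/2}$. Since $g\gtrsim r^{-2}\omega(B(y,r))$ on $B(y,r)$, convolution with $\eta_r$ gives \eqref{OTgain}.
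\end{proof}

Let $\Pi$ be the set of the $\binom N2$ coordinate projections $\pi:\R^N\to\R^2$. For a symmetric $N\times N$ matrix $H$, let $\tr_2H$ be the sum of its two smallest eigenvalues. This is the minimum of $\tr(O^THO)$ over the $N\times2$ matrices $O$ with orthonormal columns, so $\tr_2$ is superadditive. If the $H_\pi$ are nonnegative symmetric $2\times2$ matrices, then
\begin{equation}\label{CB}
\tr_2\Big(\sum_{\pi\in\Pi}\pi^TH_\pi\pi\Big)\ge\min_{\pi\in\Pi}\tr H_\pi.
\end{equation}
Indeed, the singular values of $\pi O$ are at most $1$, so $\tr((\pi O)^TH_\pi\pi O)\ge\det(\pi O)^2\tr H_\pi$, and $\sum_\pi\det(\pi O)^2=1$ by the Cauchy-Binet formula.

We use two kinds of building blocks. The first one detects unit balls that carry a large mass. For $F\in\mathcal C$ put
\[
\widehat F=\eta_1*\env[R\,F*\eta_8],\qquad R=C_1\sqrt M,
\]
where $C_1$ is a large absolute constant. By \eqref{Moreau},
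\begin{equation}\label{hatF}
|\nabla\widehat F|\le R,\qquad0\le D^2\widehat F\le I,\qquad|D^3\widehat F|\lesssim1.
\end{equation}

\begin{lemma}\label{large}
Let $\omega$ be a measure on $\R^2$ with mass $M$ and finite second moment. If $F$ minimizes $\int\widehat F\,d\omega$ in $\mathcal C$, then $\Delta\widehat F(y)\ge1/2$ whenever $\omega(B(y,1))\ge1$.
\end{lemma}
\begin{proof}
Let $\psi=RF*\eta_8$ and $\omega'=(Y_\psi)_\#(\eta_1*\omega)$. By Lemma \ref{transfer}, $F$ minimizes $\int F*\eta_8\,d\omega'$. Let $y'\in B(y,3)$. As $Y_\psi$ is $1$-Lipschitz,
\[
\omega'(B(Y_\psi(y'),8))\ge(\eta_1*\omega)(B(y,4))\ge1.
\]
By \eqref{OTgain}, $\Delta\psi(Y_\psi(y'))\ge2$ if $C_1$ is large enough. So $D^2\psi(Y_\psi(y'))$ has an eigenvalue at least $1$, and $\Delta\env[\psi](y')\ge1/2$ by \eqref{Moreau}. It remains to average in $y'$.
\end{proof}

The second kind detects concentration at small scales. Put $\beta=1+s_c$, so that $2s_c<\beta<2\le N$, and let $A=18\binom N2$. Fix $\chi\in C_c^\infty(\R^N)$ with $1_{B_2}\le\chi\le1_{B_3}$, and then $\ell\ge4$ so large that $(4^{-N}\ell^{N-\beta}-A-2)\int\chi\ge1$. For $L\ge1$, let $\mathcal S_L$ be the set of functions
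\[
\Psi(y)=\chi(y)\Big(\sum_{\pi\in\Pi}(F_\pi*\eta_{1/L})(\pi y)-A-2\Big)+\ell^{-\beta}\chi(4y/\ell),\qquad F_\pi\in\mathcal C,\quad F_\pi(0)\le12.
\]
The sum over $\pi$ lies between $0$ and $A$ on $B_3$. Each $\Psi\in\mathcal S_L$ is supported in $B_\ell$ and satisfies
\begin{equation}\label{block}
\int\Psi\,dy\ge1,\qquad|\Psi|+|\nabla\Psi|\le C,\qquad-CI\le D^2\Psi\le CLI,\qquad|D^3\Psi|\le CL^2.
\end{equation}

\begin{lemma}\label{small}
Let $\mu$ be a finite measure on $\R^N$, and let $\Psi$ minimize $\int\Psi\,d\mu$ in $\mathcal S_L\cup\{0\}$. If $|y|\le1/2$ and $\mu(B(y,\ell))<\ell^\beta\mu(B(y,1))$, then
\[
\tr_2D^2\Psi(y)\gtrsim L\Big(\frac{\mu(B(y,1/L))}{\mu(B(y,\ell))}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Every element of $\mathcal S_L$ has $\mu$-integral at most $-2\mu(B(y,1))+\ell^{-\beta}\mu(B(y,\ell))<0$. Hence $\Psi\in\mathcal S_L$. Each $F_\pi$ then minimizes $\int F*\eta_{1/L}\,d\pi_\#(\chi\mu)$ under the constraint $F(0)\le12$, and so in all of $\mathcal C$, by the last statement of Lemma \ref{OT}. Both cut-off functions equal $1$ near $y$, and we conclude by \eqref{OTgain} and \eqref{CB}.
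\end{proof}

\subsection{The case $s_c>1/2$}
By continuous dependence on the data, it is enough to prove \eqref{keyest} when $|x|u\in C([a,b];L^2)$. Set $\kappa=\frac1{N+3}$, $\iota=\frac\kappa2(1-\frac\beta2)$ and
\[
r_k=\ell^{-k},\qquad L_k=k^\kappa,\qquad a_k=k^{-1-\iota}.
\]
Given a small $\delta>0$, choose $k_0=k_0(\delta)\geq1$ such that
\begin{equation}\label{k0}
\sum_{k\ge k_0}a_k\le\delta,\qquad\text{and}\qquad a_kL_k^{N+3}\le\delta,\quad L_k\ge\delta^{-1},\quad r_k\le\delta^2\quad\text{for }k\ge k_0.
\end{equation}
Let $\mathcal I$ be a finite set of pairs $(k,v)$ with $k\ge k_0$ and $v\in N^{-1/2}\mathbb Z^N$, to be chosen later. No constant below depends on $\mathcal I$. Let $\mathcal A$ be the class of functions $\psi=\psi_0+\sum_{k\ge k_0}\psi_k$ with
\[
\psi_0(y)=\frac1\delta\sum_{\pi\in\Pi}\widehat{F_\pi}(\pi y),\qquad\psi_k(y)=a_kr_k^2\sum_{v:\,(k,v)\in\mathcal I}\Psi_{k,v}\Big(\frac y{r_k}-v\Big),
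\]
where $F_\pi\in\mathcal C$ and $\Psi_{k,v}\in\mathcal S_{L_k}\cup\{0\}$ are arbitrary. The terms of $\psi_k$ have bounded overlap, so \eqref{block} gives
\begin{equation}\label{psik}
|\nabla\psi_k|\lesssim a_kr_k,\qquad-Ca_kI\le D^2\psi_k\le Ca_kL_kI,\qquad|D^3\psi_k|\lesssim a_kL_k^2/r_k.
\end{equation}
Together with \eqref{hatF} and \eqref{k0}, this shows that
\begin{equation}\label{psi}
D^2\psi\ge-C\delta I\geq-\tfrac12I,\qquad|\nabla\psi|\le C_\delta(1+\sqrt M).
\end{equation}
We define
\begin{equation}\label{zdef}
z(t)=\min_{\psi\in\mathcal A}\int\env[\psi]\,|u(t)|^2\,dx.
\end{equation}
The minimum exists. Indeed, the values $F_\pi(0)\geq0$ stay bounded along a minimizing sequence, so we can use the Arzel\`a-Ascoli theorem and dominated convergence.

Fix $t_0\in[a,b]$ and a minimizer $\psi$ at time $t_0$. Write $f=u(t_0)$, $\phi=\env[\psi]$, $Y=Y_\psi$ and $\nu=Y_\#(|f|^2dx)$. The blocks of $\psi$ can be varied independently. By Lemma \ref{transfer}, \emph{each block minimizes its own integral against $\nu$}. Property (A1) follows from \eqref{Moreau} and \eqref{psi}. We now verify (A2) and (A3).

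\begin{lemma}\label{A2}
There are $r_*=r_*(\delta)>0$ and a finite set $\mathcal I$, independent of $t_0$, such that $\Delta\phi\ge N-1-C\delta$ on $\Omega[f]$.
\end{lemma}
\begin{proof}
Let $x\in\Omega[f]$, let $r\le r_*$ be as in \eqref{Omega}, and put $y=Y(x)$. By \eqref{Moreau} and \eqref{psi}, it suffices to show that
\begin{equation}\label{goal}
\tr_2D^2\psi(y)\ge\frac1{4\delta},
\end{equation}
since then $N-1$ eigenvalues of $D^2\psi(y)$ are at least $1/(8\delta)$. If $\nu(B(y,1))\ge1$, then Lemma \ref{large}, applied to each $\pi_\#\nu$, and \eqref{CB} give $\tr_2D^2\psi_0(y)\ge1/(2\delta)$. In this case \eqref{goal} follows from \eqref{psik}.

Assume now that $\nu(B(y,1))<1$. Let $n$ be the largest integer with $r_n\ge2r$; it is as large as we wish if $r_*$ is small. By H\"older's inequality, $\|f\|_{L^{\sigma_c}(B(x,r))}\ge c_\delta$. Since $u([a,b])$ is compact in $L^{\sigma_c}$, it follows that $n$ and $|x|$ are bounded uniformly in $t_0$, and so is $|y|$ by \eqref{Moreau} and \eqref{psi}. We may therefore choose $\mathcal I$ so that, for every such $y$ and every $k_0\le k\le n$, it contains a pair $(k,v)$ with $|y/r_k-v|\le1/2$.

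Put $q_k=r_k^{-\beta}\nu(B(y,r_k))$. As $Y$ is $2$-Lipschitz,
\[
q_0<1,\qquad q_{k+1}\le\ell^\beta q_k,\qquad q_n\ge c_\delta\,\ell^{(\beta-2s_c)n}.
\]
Call $k\in\{1,\dots,n\}$ good if $q_j>q_{k-1}$ for all $k\le j\le n$. We count the good indices as in Pliss's lemma. For each integer $i\ge0$ with $\ell^{i\beta}<q_n$, let $k(i)-1$ be the last index below $n$ at which $q\le\ell^{i\beta}$. Then $k(i)$ is good, and $q_{k(i)}\le\ell^{(i+1)\beta}$, so $k(i)$ is strictly increasing in $i$. Thus at least $(1-2s_c/\beta)n-C_\delta$ indices are good. We discard those with $k<k_0$, and the $O(\log n)$ indices with $r_k/L_k<r_n$. If $n$ is large in terms of $\delta$, at least $cn$ good indices remain.

Let $k$ be one of them, and let $j\in[k,n]$ be the first index with $r_j\le r_k/L_k$. From $q_k>q_{k-1}$ and $q_j>q_{k-1}$ we get
\[
\nu(B(y,\ell r_k))<\ell^\beta\nu(B(y,r_k)),\qquad\nu(B(y,r_k/L_k))\gtrsim L_k^{-\beta}\nu(B(y,\ell r_k)).
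\]
We apply Lemma \ref{small} to $\Psi_{k,v}$ and to the image of $\nu$ under $y'\mapsto y'/r_k-v$. It shows that this block contributes at least $ca_kL_k^{1-\beta/2}=ck^{\iota-1}\ge cn^{\iota-1}$ to $\tr_2D^2\psi(y)$. All the other blocks together contribute at least $-C\delta$. Hence $\tr_2D^2\psi(y)\ge cn^\iota-C\delta$, which gives \eqref{goal} if $r_*$ is small enough.
\end{proof}

For (A3), the point is that a small block has positive mean. So it is not used where $|f|$ is almost constant.

\begin{lemma}\label{A3}
Let $h=|f|$ and $G$ be as in Lemma \ref{GN}. Then $h|D^3\phi|\lesssim\delta G+\delta^{-1}h$ almost everywhere.
\end{lemma}
\begin{proof}
Let $x_0$ satisfy \eqref{Poinc} and put $y_0=Y(x_0)$. We have $|D^3\psi_0|\lesssim\delta^{-1}$. By \eqref{Moreau}, we may therefore assume that $y_0/r_k-v$ lies in the support of some $\Psi=\Psi_{k,v}\ne0$, and we take the largest such $k$. The sequence $a_jL_j^2/r_j$ at least doubles at each step, so
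\[
|D^3(\psi-\psi_0)(y_0)|\lesssim a_kL_k^2/r_k.
\]
In view of \eqref{k0}, it remains to prove that
\begin{equation}\label{claim}
h(x_0)\lesssim L_k^{N+1}r_kG(x_0).
\end{equation}

Let $\psi_{<k}=\psi_0+\sum_{k_0\le j<k}\psi_j$ and $T=I+D^2\psi_{<k}(y_0)$. By \eqref{hatF}, \eqref{k0} and \eqref{psik},
\[
\tfrac12I\le T\le CL_kI,\qquad|D^3\psi_{<k}|\lesssim\delta/r_k,\qquad|\nabla(\psi-\psi_{<k})|\lesssim\delta r_k.
\]
Since $Y^{-1}(y)=y+\nabla\psi(y)$, Taylor's formula gives
\begin{equation}\label{affine}
|Y^{-1}(y)-x_0-T(y-y_0)|\lesssim\delta r_k\quad\text{for }|y-y_0|\le2\ell r_k.
\end{equation}
Let $Y_0(x)=y_0+T^{-1}(x-x_0)$, $\zeta=\Psi(Y/r_k-v)$ and $\zeta_0=\Psi(Y_0/r_k-v)$. If $\zeta(x)\ne0$ or $\zeta_0(x)\ne0$, we can apply \eqref{affine} with $y=Y(x)$ or $y=Y_0(x)$, respectively. In both cases $|Y(x)-Y_0(x)|\lesssim\delta r_k$, because $Y$ and $Y_0$ are $2$-Lipschitz. Hence $|\zeta-\zeta_0|\lesssim\delta$, and both functions vanish outside $x_0+T(B_{Cr_k})$. This set is contained in a ball $B=B(x_0,CL_kr_k)$. By \eqref{block}, for $\delta$ small,
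\[
\int\zeta\,dx\ge(1-C\delta)\,r_k^N\det T\gtrsim r_k^N.
\]
On the other hand, comparing $\Psi$ with the competitor $0$ gives $\int\zeta h^2dx\le0$. Put $X=L_kr_kG(x_0)$. By \eqref{Poinc},
\[
r_k^Nh(x_0)^2\lesssim\int\zeta\,(h(x_0)^2-h^2)\,dx\lesssim\int_B|h(x_0)^2-h^2|\,dx\lesssim(L_kr_k)^N\big(h(x_0)X+X^2\big).
\]
Therefore $h(x_0)\lesssim L_k^NX$, which is \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $s_c>1/2$]
We have proved (A1)--(A3) with $C_0$ independent of $\delta$. Fix $\delta$ small. For each $t_0$ we have $z\le z_\phi$, with equality at $t_0$. Also, by \eqref{Moreau}, \eqref{psi} and Lemma \ref{virial}, the function $z$ is Lipschitz and
\[
|z'(t)|^2\lesssim M(1+M)K[u(t)]\quad\text{for a.e. }t.
\]
Lemmas \ref{barrier} and \ref{adapted} give $z''\le-cK[u(t)]+C(E_++M)$. Take $\vartheta\in C_c^\infty((a,b))$ with $1_I\le\vartheta\le1$ and $|\vartheta'|\lesssim1/\tau$. Testing with $\vartheta^2$, we find
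\[
c\int\vartheta^2K\,dt\le C(E_++M)\tau+2\int\vartheta\vartheta'z'\,dt\le C(E_++M)\tau+\frac c2\int\vartheta^2K\,dt+\frac{CM(1+M)}\tau.
\]
This is \eqref{keyest} with $d_*=2$.
\end{proof}

\subsection{Proof of the upper bound}
\begin{proof}[Proof of Theorem \ref{thm1}]
If $s_c=1/2$, we let $b\uparrow T^*$ in \eqref{keyest1} and obtain \eqref{finvar}. The left-hand side of \eqref{main} then tends to $0$, while $\gamma_*=1$. So we may assume that $s_c\ne1/2$, in which case $\gamma_*<1$.

Applying \eqref{keyest} to $u_\lambda$ we get, for every $\lambda>0$ and every $[a,b]\subset[0,T^*)$,
\[
\frac1\tau\int_IK[u(t)]\,dt\lesssim E_++\frac M{\lambda^2}+\frac{M\lambda^2}{\tau^2}\Big(1+(M\lambda^{-2s_c})^{2/d_*}\Big).
\]
Choose $\lambda=(\tau M^{-1/d_*})^{\gamma_*}$. If $\tau$ is small, then $M\lambda^{-2s_c}\ge1$ and $E_+\le M\lambda^{-2}$, and the right-hand side is $O(M\lambda^{-2})$. With $[a,b]=[T^*-2s,T^*-s/2]$ this reads
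\[
\int_{T^*-3s/2}^{T^*-s}(T^*-t')K[u(t')]\,dt'\lesssim M^{1+2\gamma_*/d_*}s^{2-2\gamma_*}.
\]
Summing over $s=(2/3)^j(T^*-t)$, $j\ge1$, we obtain \eqref{main}.
\end{proof}

\section{Solutions collapsing on spheres}\label{Spheres}

In this section we prove Theorem \ref{thm2}; the notation of Section \ref{Upper} is no longer in use. As in \cite{MRS14}, we build an approximate solution of high order, control the error by an energy functional with a localized momentum term, and solve backward from the blow-up time, an idea due to Merle \cite{Me}. The conservation laws will determine the parameters.

Put $n=N-d$ and $\alpha=1-2s_c/d\in(0,1)$. Then $\gamma_d=\frac1{1+\alpha}$ and $\frac2\sigma-n=d\alpha>0$, so the nonlinearity $f(u)=|u|^{2\sigma}u$ is mass-subcritical in $\R^n$. We write $a\cdot b=\re(a\bar b)$ for complex numbers and $\langle g_1,g_2\rangle=\int g_1\cdot g_2$, with Lebesgue measure on $\R^n$ or $\R^N$.

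\subsection{The approximate solution}
Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^{2\sigma+1}=0$ in $\R^n$. It satisfies $Q\sim\langle y\rangle^{-(n-1)/2}e^{-|y|}$. Its energy in $\R^n$ is negative, and we define $\beta_*>0$ by $\beta_*^2\|Q\|_{L^2}^2=-2E[Q]$. Let $\Lambda=\frac1\sigma+y\cdot\nabla$ and
\begin{gather*}
Lv=-\Delta v+v-f'(Q)v=L_+\re v+iL_-\im v,\\
Z_1=\Lambda Q,\qquad Z_2=\partial_1Q,\qquad Z_3=iy_1Q,\qquad Z_4=-iQ.
\end{gather*}
All functions of $y$ below are even in each of $y_2,\dots,y_n$. We have $LZ_1=-2iZ_4$, $LZ_3=-2iZ_2$ and $LZ_2=LZ_4=0$. Since $\langle\Lambda Q,Q\rangle\ne0$ and $\langle y_1Q,\partial_1Q\rangle\ne0$, the matrix $\langle Z_j,iZ_l\rangle$ is invertible. By Weinstein \cite{We} and Kwong \cite{Kw}, in this symmetry class $\ker L_+=\R\,\partial_1Q$, $\ker L_-=\R\,Q$, and
\begin{equation}\label{coerc}
\langle Lv,v\rangle\ge c\|v\|_{H^1}^2-C\sum_{j=1}^4\langle v,iZ_j\rangle^2.
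\end{equation}
Let $\mathcal Y$ be the space of smooth functions in this class whose derivatives of each order $\geq0$ are bounded by a polynomial times $Q$. It contains $Q$. If $g\in\mathcal Y$ is real and orthogonal to $\ker L_\pm$, then $L_\pm v=g$ has a solution in $\mathcal Y$. This is a standard consequence of the Fredholm alternative and of the decay of the kernel of $(1-\Delta)^{-1}$.

Write $x=(x',x'')\in\R^{d+1}\times\R^{n-1}$. Given parameters $p=(\lambda,r,\beta,\vartheta)$ with $\lambda,r>0$, put
\[
\eps=\frac\lambda r,\qquad y=\Big(\frac{|x'|-r}\lambda,\frac{x''}\lambda\Big),\qquad(\mathcal T_pv)(x)=\lambda^{-1/\sigma}e^{i\vartheta-i\beta y_1}v(y).
\]
Then
\begin{equation}\label{measure}
\|\mathcal T_pv\|_{L^2(\R^N)}^2=J\int_{1+\eps y_1>0}|v|^2(1+\eps y_1)^d\,dy,\qquad J=|\mathbb S^d|\,(r/\lambda^\alpha)^d.
\end{equation}
When $p$ depends on time, we denote $\lambda^2\partial_t$ by a dot and set
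\[
\mu_1=\frac{\dot\lambda}\lambda,\qquad\mu_2=\frac{\dot r}\lambda+2\beta,\qquad\mu_3=\dot\beta-\beta\frac{\dot\lambda}\lambda,\qquad\mu_4=\dot\vartheta+\beta\frac{\dot r}\lambda+\beta^2-1.
\]
Thus $\dot\eps=\eps(\mu_1+2\beta\eps-\eps\mu_2)$ and $\dot\beta=\mu_3+\beta\mu_1$. A direct computation shows that $u=\mathcal T_pv$ satisfies $\lambda^2(i\partial_tu+\Delta u+f(u))=\mathcal T_p\,\mathcal S(v)$, where
\[
\mathcal S(v)=i\dot v+\Delta v-v+f(v)+\frac{d\eps}{1+\eps y_1}(\partial_1-i\beta)v-i\mu_1\Lambda v-i\mu_2\partial_1v+\mu_3y_1v-\mu_4v.
\]
We look for a profile $P(\eps,\beta,y)$ and real functions $A(\eps,\beta)$, $B(\eps,\beta)$ such that $\mathcal S(P)$ is small when $\mu=(A,0,B,0)$. For this value of $\mu$, $\mathcal S(P)$ equals
\begin{align*}
\mathcal E={}&i\eps(A+2\beta\eps)\partial_\eps P+i(B+\beta A)\partial_\beta P+\Delta P-P+f(P)\\
&+\frac{d\eps}{1+\eps y_1}(\partial_1-i\beta)P-iA\Lambda P+By_1P.
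\end{align*}

Let $m$ be a large integer, to be fixed later, and let $\beta\in[\beta_*/2,2\beta_*]$. We always assume that $\eps$ is small in terms of $m$. \emph{Constants do not depend on $m$ unless they are written $C_m$.} Fix a radial $\chi\in C_c^\infty(\R^n)$ with $1_{B_2}\le\chi\le1_{B_3}$.

\begin{lemma}\label{approx}
There are polynomials $P_j(\beta)$ with coefficients in $\mathcal Y$ and real polynomials $A_j(\beta)$, $B_j(\beta)$, $j\ge1$, with the following property. For each $m$ there is $\kappa\in(0,1/4)$ such that, with $\chi_\eps=\chi(\eps^\kappa y)$ and
\[
P=\chi_\eps\Big(Q+\sum_{j=1}^m\eps^jP_j\Big),\qquad A=\sum_{j=1}^m\eps^jA_j,\qquad B=\sum_{j=1}^m\eps^jB_j,
\]
we have $|P-Q|\le Q/2$ where $\chi_\eps=1$, and $\|\mathcal E\|_{H^1(\R^n)}\le C_m\eps^{m+1}$.
\end{lemma}
\begin{proof}
First omit $\chi_\eps$ and expand $\mathcal E$ formally in powers of $\eps$, writing $f(P)=Q^{2\sigma+1}f(P/Q)$ and using the Taylor series of $f$ at $1$. The constant term vanishes. The coefficient of $\eps^j$ is
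\[
-LP_j-iA_j\Lambda Q+B_jy_1Q+H_j,
\]
where $H_j$ is a polynomial in $\beta$ with coefficients in $\mathcal Y$, determined by the $P_l,A_l,B_l$ with $l<j$. Choose $B_j$ and $A_j$ so that
\[
\langle B_jy_1Q+\re H_j,\partial_1Q\rangle=0,\qquad\langle\im H_j-A_j\Lambda Q,Q\rangle=0.
\]
We can then choose $P_j$ so that the coefficient vanishes.

Since $|P_j|\le C_m\langle y\rangle^{C_m}Q$ for $j\le m$, we have $\sum_{j\le m}\eps^j|P_j|\le Q/2$ on the support of $\chi_\eps$ if $\kappa$ is small. Where $\chi_\eps=1$, Taylor's formula gives $|\mathcal E|+|\nabla\mathcal E|\le C_m\eps^{m+1}\langle y\rangle^{C_m}Q$. On the rest of the support, $\mathcal E$ and $\nabla\mathcal E$ are $O(\exp(-\eps^{-\kappa}))$.
\end{proof}

Let $\varsigma=\min\{\sigma,\frac12\}$ and $\|Z\|_*=\sum_{|l|\le2}\sup Q^{\varsigma-1}|\partial^lZ|$. This norm is finite on $\mathcal Y$, and the cut-off changes it only by exponentially small amounts. Since $P_1,A_1,B_1$ do not depend on $m$, we have $|A|+|B|+\|P-Q\|_*\lesssim\eps$. For general $\mu$, put $\tilde\mu=\mu-(A,0,B,0)$. Then
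\begin{equation}\label{SP}
\mathcal S(P)=\mathcal E-i\sum_{j=1}^4\tilde\mu_j\tilde Z_j,\qquad\|\tilde Z_j-Z_j\|_*\lesssim\eps,
\end{equation}
where $\tilde Z_1=(\Lambda-\eps\partial_\eps-\beta\partial_\beta)P$, $\tilde Z_2=(\partial_1+\eps^2\partial_\eps)P$, $\tilde Z_3=(iy_1-\partial_\beta)P$ and $\tilde Z_4=-iP$.

\subsection{Backward estimates}
We place the blow-up time at $0$ and set
\[
\lambda_*(t)=(c_*|t|)^{\frac1{1+\alpha}},\qquad c_*=2\beta_*\Big(1+\frac1\alpha\Big),\qquad\theta=\frac{1-\alpha}{1+\alpha}.
\]

\begin{prop}\label{back}
If $m$ is large enough, there is $t_0<0$ with the following property. For every $t_1\in(t_0,0)$ there are a solution $u\in C([t_0,t_1];H^1)$ and parameters $p(t)$ such that, on $[t_0,t_1]$,
\begin{equation}\label{param}
\Big|\frac\lambda{\lambda_*}-1\Big|+\Big|\frac r{\lambda_*^\alpha}-1\Big|+|\beta-\beta_*|\lesssim|t|^\theta,
\end{equation}
and $w=u-\mathcal T_pP$ satisfies $X:=(\|w\|_{L^2}^2+\lambda^2\|\nabla w\|_{L^2}^2)^{1/2}\le\eps^{m-1}$.
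\end{prop}

\begin{proof}
\emph{Step 1. Setting of the continuity argument.} Put $U=\mathcal T_pP$. By \eqref{measure},
\begin{equation}\label{ME}
M[U]=J\big(\|Q\|_{L^2}^2+O(\eps)\big),\qquad\lambda^2E[U]=J\Big(\frac{\beta^2-\beta_*^2}2\|Q\|_{L^2}^2+O(\eps)\Big).
\end{equation}
At time $t_1$ take $\lambda=\lambda_*$, $r=\lambda_*^\alpha$, $\vartheta=0$ and, by the intermediate value theorem, $\beta=\beta_*+O(\eps)$ such that $E[U]=0$. Let $u$ be the solution with $u(t_1)=U$. It is an $H^2$ solution \cite[Section 5.3]{Caz}, radial in $x'$ and even in each coordinate of $x''$. For $t\le t_1$ we write $u=U+w$ and $w=\mathcal T_pv$, with $p(t)$ determined by
\begin{equation}\label{orth}
\langle v,i\chi_\eps Z_j\rangle=0,\qquad j=1,\dots,4.
\end{equation}
Since $\langle Z_j,iZ_l\rangle$ is invertible, the implicit function theorem provides a $C^1$ curve $p(t)$. The solution and the curve can be continued backward in $[t_0,t_1]$ as long as
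\begin{equation}\label{boot}
\frac\lambda{\lambda_*},\ \frac r{\lambda_*^\alpha},\ \frac\beta{\beta_*}\in\Big[\frac12,2\Big],\qquad X\le\eps^{m-1}.
\end{equation}
We assume \eqref{boot} on an interval ending at $t_1$ and improve it strictly. On this interval $J\sim1$, $\eps\sim|t|^\theta$ and $\eps/\lambda^2\sim1/|t|$. Also, $X$ is comparable to the $H^1$ norm of $v$ with the weight $(1+\eps y_1)^d$. Since $\lambda$ is comparable to a fixed power of $\eps$, the Gagliardo-Nirenberg inequality in $\R^N$ gives, for $m$ large,
\begin{equation}\label{super}
\lambda^2\int|w|^{2\sigma+2}\,dx\lesssim\lambda^{2-N\sigma}X^{2\sigma+2}\le\eps X^2.
\end{equation}

Let $\mathcal N(P,v)=f(P+v)-f(P)-f'(P)v$. For $Z$ supported in the support of $\chi_\eps$, we claim that
\begin{equation}\label{quad}
\int|\mathcal N(P,v)||Z|\,dy\lesssim\|Z\|_*(X^2+\eps^{2m}).
\end{equation}
Where $\chi_\eps=1$ we have $|P|\sim Q$. There $|\mathcal N|\lesssim Q^{2\sigma-1}|v|^2$ if $2\sigma\le1$, and $|\mathcal N|\lesssim Q^{2\sigma-1}|v|^2+|v|^{2\sigma+1}$ if $2\sigma>1$. By the Sobolev embedding in $\R^n$, this region contributes $O(\|Z\|_*X^2)$. On the rest of the support, $|\mathcal N|\lesssim|v|+|v|^{2\sigma+1}$ and $|Z|\lesssim\|Z\|_*\exp(-\eps^{-\kappa})$. This proves \eqref{quad}.

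\emph{Step 2. The parameters.} Pair the equation $\mathcal S(P+v)-\mathcal S(P)=-\mathcal S(P)$ with $\chi_\eps Z_l$. We use \eqref{orth} to move the time derivative from $v$ to $\chi_\eps$, and we integrate by parts in $y$. The left-hand side is then $O((1+|\tilde\mu|)X)$. By \eqref{SP} and the invertibility of $\langle Z_j,iZ_l\rangle$,
\begin{equation}\label{mod}
|\tilde\mu|\lesssim X+C_m\eps^{m+1},\qquad\text{and so}\qquad|\mu|+|\dot\beta|+|\dot r/r|\lesssim\eps.
\end{equation}
By \eqref{boot} and \eqref{super}, the expansions \eqref{ME} also hold with $u$ in place of $U$. Conservation of mass gives $r=\lambda^\alpha(1+O(|t|^\theta))$, and $E[u]=0$ gives $\beta=\beta_*+O(|t|^\theta)$. Therefore
\[
\frac d{dt}r^{1+1/\alpha}=\Big(1+\frac1\alpha\Big)\frac{r^{1/\alpha}}\lambda(\mu_2-2\beta)=-c_*+O(|t|^\theta).
\]
Integrating from $t_1$, we obtain \eqref{param}.

\emph{Step 3. The energy functional.} Fix $\zeta\in C_c^\infty((\frac12,2))$ with $0\le\zeta\le1$ and $\zeta=1$ near $1$. Let
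\[
V=-\frac{2\beta}\lambda\,\zeta\Big(\frac{|x'|}r\Big)\frac{(x',0)}{|x'|},\qquad D=V\cdot\nabla+\tfrac12\dv V,\qquad\omega=\frac{1+\beta^2}{\lambda^2},\qquad S=\omega+iD.
\]
The operator $S$ is symmetric. Put $g=f(U+w)-f(U)$ and
\[
\Phi=\frac{|U+w|^{2\sigma+2}-|U|^{2\sigma+2}}{2\sigma+2}-f(U)\cdot w,\qquad\mathcal F=\frac12\|\nabla w\|_{L^2}^2+\frac12\langle Sw,w\rangle-\int\Phi\,dx.
\]
We claim that
\begin{equation}\label{Fcoerc}
\lambda^2\mathcal F\sim X^2.
\end{equation}
For any $\delta>0$ we have $|\Phi-\frac12f'(U)w\cdot w|\le\delta|U|^{2\sigma}|w|^2+C_\delta|w|^{2\sigma+2}$. By \eqref{super}, it is therefore enough to bound from below the quadratic form
\[
\mathfrak q(w)=\lambda^2\int\big(|\nabla w|^2+\omega|w|^2-\im(\bar w\,V\cdot\nabla w)-f'(U)w\cdot w\big)\,dx,
\]
the upper bound being clear. Take smooth radial functions of $\sqrt\eps\,y$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ for $|y|\le\eps^{-1/2}$ and $\chi_1=0$ for $|y|\ge2\eps^{-1/2}$. Then $\mathfrak q(w)=\mathfrak q(\chi_1w)+\mathfrak q(\chi_2w)+O(\eps X^2)$. On the support of $\chi_2$ we have $U=0$, and the form is coercive there because $\lambda|V|\le2\beta$ and $\lambda^2\omega=1+\beta^2$. On the support of $\chi_1$ we have $\zeta=1$ and $(1+\eps y_1)^d=1+o(1)$, and a computation gives
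\[
\mathfrak q(\chi_1w)=J\langle L(\chi_1v),\chi_1v\rangle+o(X^2)\quad\text{as }\eps\to0.
\]
By \eqref{orth}, $\langle\chi_1v,iZ_j\rangle=o(X)$. So \eqref{Fcoerc} follows from \eqref{coerc}.

\emph{Step 4. The time derivative of $\mathcal F$.} Let $H=-\Delta w-g$ and $\mathcal N=\mathcal N(U,w)$. Then $\partial_tw=-iH+i\lambda^{-2}\mathcal T_p\mathcal S(P)$. The partial derivatives of $\Phi$ in $w$ and $U$ are $g$ and $\mathcal N$. Phase invariance and the chain rule thus give
\[
g\cdot iw+\mathcal N\cdot iU=0,\qquad\partial_j\Phi=g\cdot\partial_jw+\mathcal N\cdot\partial_jU.
\]
Using these relations to expand $\langle H+Sw,-iH\rangle=\langle i\omega w-Dw,H\rangle$, we obtain
\begin{equation}\label{dF}
\begin{aligned}
\frac{d\mathcal F}{dt}={}&\frac12\langle(\partial_tS)w,w\rangle+\langle Dw,\Delta w\rangle-\int\dv V\,\big(\Phi-\tfrac12g\cdot w\big)\,dx\\
&-\langle\mathcal N,\partial_tU-i\omega U+V\cdot\nabla U\rangle+\lambda^{-2}\langle H+Sw,i\mathcal T_p\mathcal S(P)\rangle.
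\end{aligned}
\end{equation}
By \eqref{mod},
\[
\lambda^4|\partial_t\omega|+\lambda^3|\partial_tV|+\lambda^2|\nabla V|+\lambda^3|\nabla^2V|\lesssim\eps.
\]
Moreover, $|\Phi|+|g\cdot w|\lesssim\lambda^{-2}|w|^2+|w|^{2\sigma+2}$ and
\[
\langle Dw,\Delta w\rangle=-\sum_{j,k}\int\partial_jV_k\,\partial_kw\cdot\partial_jw\,dx-\frac14\int\nabla\dv V\cdot\nabla|w|^2\,dx.
\]
So the first three terms in \eqref{dF} are $O(\lambda^{-4}\eps X^2)$. For the fourth one, we compute
\[
\lambda^2(\partial_tU-i\omega U+V\cdot\nabla U)=\mathcal T_pZ,\qquad Z=\dot P-\mu_1\Lambda P-\mu_2\partial_1P-i\mu_3y_1P+i\mu_4P.
\]
Since $\|Z\|_*\lesssim\eps$, \eqref{quad} shows that this term is $O(\lambda^{-4}\eps(X^2+\eps^{2m}))$.

For the last term, note that on the support of $\chi_\eps$
\[
\lambda^2(H+Sw)=\mathcal T_p\Big(-\Delta v-\frac{d\eps}{1+\eps y_1}\partial_1v+v-f'(P)v-\mathcal N(P,v)\Big).
\]
By \eqref{SP}, $i\mathcal S(P)=i\mathcal E+\sum_j\tilde\mu_j\tilde Z_j$. After one integration by parts, $\mathcal E$ contributes at most $C_m\lambda^{-4}\eps^{m+1}X$. Where $\chi_\eps=1$ we have $|f'(P)-f'(Q)|\lesssim Q^{2\sigma-1}|P-Q|\lesssim\eps$, and elsewhere $\tilde Z_j$ is exponentially small. Integrating by parts and using \eqref{measure}, \eqref{SP} and \eqref{quad}, we get
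\[
\lambda^2\langle H+Sw,\mathcal T_p\tilde Z_j\rangle=J\langle v,\chi_\eps LZ_j\rangle+O(\eps X+X^2+\eps^{2m}).
\]
The first term on the right vanishes by \eqref{orth}, because each $LZ_j$ is a real multiple of some $iZ_l$. We multiply by $\tilde\mu_j$ and use \eqref{mod}. Collecting all the terms,
\[
\lambda^4\Big|\frac{d\mathcal F}{dt}\Big|\lesssim\eps X^2+C_m\eps^{2m+1}.
\]

\emph{Step 5. Conclusion.} By Step 4, \eqref{mod} and \eqref{Fcoerc}, the function $\mathcal H=\lambda^2\mathcal F$ satisfies
\[
|\mathcal H'(t)|\le\frac{C_2}{|t|}\mathcal H(t)+C_m|t|^{2m\theta-1},\qquad\mathcal H(t_1)=0,
\]
with $C_2$ independent of $m$. We now fix $m$ large, with $2m\theta>C_2$. Gronwall's lemma gives
\[
\mathcal H(t)\le C_m\int_{|t_1|}^{|t|}\Big(\frac{|t|}s\Big)^{C_2}s^{2m\theta-1}\,ds\le C_m|t|^{2m\theta}.
\]
Hence $X\le C_m\eps^m$. If $|t_0|$ is small, this bound and \eqref{param} strictly improve \eqref{boot}, and the proposition follows.
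\end{proof}

\subsection{Existence of blow-up solutions}
\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Proposition \ref{back} along a sequence $t_1\uparrow0$. On each compact subinterval of $[t_0,0)$ the resulting solutions are bounded in $L^\infty_tH^1$, and their time derivatives are bounded in $L^\infty_tH^{-1}$. A subsequence therefore converges weakly in $H^1$, for every $t\in[t_0,0)$, to some $u\in L^\infty_{\rm loc}([t_0,0);H^1)$. By local compactness, $u$ solves the equation. By the uniqueness of such solutions \cite[Section 4.2]{Caz}, $u\in C([t_0,0);H^1)$.

For fixed $t$, the parameters converge along a further subsequence (with $\vartheta$ taken modulo $2\pi$). By weak lower semicontinuity, the conclusions of Proposition \ref{back} hold for $u(t)$. They give the stated concentration and, by \eqref{measure},
\[
\lim_{t\uparrow0}\lambda_*(t)^2\|\nabla u(t)\|_{L^2}^2=|\mathbb S^d|\big(\|\nabla Q\|_{L^2}^2+\beta_*^2\|Q\|_{L^2}^2\big).
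\]
Since $\lambda_*(t)=(c_*|t|)^{\gamma_d}$, a translation in time completes the proof.
\end{proof}

\begin{rem}
The two theorems also determine the fastest growth of the scaling invariant Lebesgue norm, for which \cite{MR,CCF} give logarithmic lower bounds in their settings. By H\"older's inequality, $\|u\|_{L^{\sigma_c}}^{\sigma_c}\le M^{1-s_c}W^{s_c}$, and $W=(\sigma+1)(K-2E)$. So Theorem \ref{thm1} gives
\[
\liminf_{t\to T^*}\,(T^*-t)^{2s_c\gamma_*}\|u(t)\|_{L^{\sigma_c}}^{\sigma_c}<\infty.
\]
The solutions above satisfy $\|u(t)\|_{L^{\sigma_c}}^{\sigma_c}\gtrsim\lambda^{-2s_c}$, since a fixed amount of their mass lies in a set of measure $O(r^d\lambda^n)=O(\lambda^{2/\sigma})$. Hence this exponent is optimal in the range of Corollary \ref{cor}.
\end{rem}

\end{document}
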